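\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Aut}{\operatorname{Aut}}
\begin{document}

\title[Super-exponential torsion]{Super-exponential torsion in the integral homology of the mapping class groups and of the moduli spaces of curves.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the torsion in the integral homology of the unbordered mapping class groups grows super-exponentially with the genus $g$. Fix a prime $p$ and a positive number of punctures. In any two consecutive degrees above the virtual cohomological dimension, the number of cyclic $p$-primary summands is $g^{2g/p}$ up to an exponential factor. We obtain the same lower bound for closed surfaces in high degrees. The moduli spaces of curves also have super-exponentially much torsion, and for them it appears inside Harer's stable range. Finally, we show that Godin's unstable Kudo-Araki-Dyer-Lashof operations detect every mod $p$ homology class of the bordered mapping class groups.
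\end{abstract}

\maketitle

\section{Introduction}

Write $S_{g,n}$ for a compact oriented surface of genus $g$ with $n$ boundary circles. Isotopy classes of diffeomorphisms fixing the boundary pointwise form the \emph{bordered mapping class group} $\cM(S_{g,n};\partial)$. If we only require that the orientation and each boundary circle be preserved, we get the \emph{unbordered mapping class group} $\cM(S_{g,n})$. It is called \emph{punctured} when $n\geq1$. It acts with finite stabilizers on Teichm\"uller space, and the quotient $M_{g,n}$ is the coarse moduli space of curves with $n$ marked points. The group $\cM(S_{g,n})$ and the variety $M_{g,n}$ have the same rational homology, but their torsion may differ.

Harer's stability theorem \cite{Harer85}, with the range of Boldsen \cite{Boldsen} and Randal-Williams \cite{RW}, gives isomorphisms
\begin{equation}\label{eq:stable}
H_k(\cM(S_{g,n};\partial))\cong H_k(\cM_\infty)\qquad n\geq0,\quad k\leq (2g-2)/3,
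\end{equation}
where $\cM_\infty$ is the stable mapping class group. Madsen and Weiss \cite{MW} proved that $\cM_\infty$ has the homology of $\Omega_0^\infty\mathbb{CP}^\infty_{-1}$, and Galatius \cite{Galatius} computed this homology modulo every prime.

Outside this range, complete integral computations exist only in small genus. Godin \cite{Godin} built a complex of fat graphs which computes the integral homology of the bordered groups. Using a circle action, she obtained from it the homology of $\cM(S_{1,1})$ and $\cM(S_{2,1})$. Later computations are surveyed in \cite{BBK}. Most of the cyclic summands in these tables are finite. Our aim is to find out how much torsion there is when the genus is large.

\subsection{Euler characteristics and torsion.}

For the free part, the corresponding question was answered by Harer and Zagier \cite{HZ}. They proved that $\cM(S_{g,1})$ has orbifold Euler characteristic $\zeta(1-2g)$ and deduced that its rational homology grows super-exponentially. The Euler characteristic of a group does not see the torsion in its homology.

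Torsion classes were constructed by Charney and Lee \cite{CL} and by Glover and Mislin \cite{GM}. Jekel and Jim\'enez Rolland \cite{JJ} studied those given by powers of the Euler class. The stable torsion is abundant, but it grows at most exponentially (see lemma \ref{lem:stable}). Above the virtual cohomological dimension, Brown's theory \cite[Chapter X]{Brown} expresses the cohomology in terms of normalizers of finite subgroups; see also Adem \cite{Adem}. Lu \cite{Lu} carried out this computation in low genus. The closest result to ours is due to Chen, Glover and Jensen \cite{CGJ}. They treat families in which the number of punctures is proportional to the genus, so that all the quotient surfaces are spheres, and their answers grow factorially with the number of punctures. Euler characteristics of centralizers also appear in the chromatic Harer-Zagier formula of Heuts and Patchkoria \cite{HP}. For a fixed number of punctures, we know of no earlier super-exponential lower bound on torsion.

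\subsection{Results.}

Fix a prime $p$. For a space or a group $Z$ of finite type, let
\[\tau_k(Z)=\dim H_k(Z;\Fp)-\dim H_k(Z;\bQ).\]
This is the number of finite cyclic $p$-primary summands of $H_k(Z;\bZ)\oplus H_{k-1}(Z;\bZ)$. The letter $c$ will denote a constant larger than $1$ which depends only on $p$ and $n$ and may change from line to line.

For $n\geq1$, the virtual cohomological dimension of $\cM(S_{g,n})$ is $4g-4+n$ by \cite{Harer86}. In section \ref{sec:groups}, we find the growth rate of the torsion in every higher degree.

\begin{theorem}\label{thm:punctured}
Fix $n\geq1$. For all large $g$ and every $k>4g-4+n$,
\[c^{-g}g^{2g/p}\ \leq\ \tau_k(\cM(S_{g,n}))\ \leq\ c^{g}g^{2g/p}.\]
\end{theorem}

\begin{theorem}\label{thm:closed}
For all large $g$, the inequality
\[\tau_k(\cM(S_{g,0}))\ \geq\ c^{-g}g^{2g/p}\]
holds for at least one $k$ in each interval $[k_0,k_0+g^2]$ with $k_0\geq6g-5$ an integer. If $p\geq5$, it holds for every $k\geq 6g-5$.
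\end{theorem}

The variety $M_{g,n}$ has no homology in high degrees. In section \ref{sec:moduli}, we find its torsion in low degrees, where its rational homology is stable and small.

\begin{theorem}\label{thm:moduli}
Fix $n\geq0$ and $\alpha>0$. If $n=0$, assume that $p\geq5$. For all large $g$ and every $k$ with $\alpha g\leq k\leq(2g-2)/3$,
\[\tau_k(M_{g,n})\ \geq\ c^{-g}g^{\min(k/2,\;2g/p)}.\]
\end{theorem}

These lower bounds come from one construction. We glue $p$ copies of a surface of genus $h$ symmetrically onto a cyclic cover of the sphere. This turns the homology of the bordered group in genus $h$, including the classes counted by Harer and Zagier, into torsion in genus at least $ph$.

When the cover is itself a sphere, this gluing defines Godin's operations
\[Q_{i,p}:H_k(\cM(S_{h,1};\partial);\Fp)\longrightarrow H_{pk+i}(\cM(S_{ph,1});\Fp),\]
which are based on an idea of Cohen and Tillmann \cite{CT}. In \cite{Godin} they are evaluated on the class of a point for $p=2$ and $h=1$. In section \ref{sec:ops}, we prove that they lose no information.

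\begin{theorem}\label{thm:ops}
Let $h\geq1$, let $x\in H_k(\cM(S_{h,1};\partial);\Fp)$ be non-zero, and assume that $pk+i\geq4ph-2$. If $p$ is odd and $i$ is even, then $Q_{i,p}(x)\neq0$. If $p=2$, then $Q_{i,2}(x)$ and $Q_{i+1,2}(x)$ are not both zero.
\end{theorem}

\subsection{Remark.}

The topological tools are classical. We use Borel's form of Smith theory \cite{Borel}, and for closed surfaces we pass to a unitary group as in Quillen \cite{Quillen}. The use of the circle action and of symmetric fat graphs comes from \cite{Godin}.

We do not prove that the bordered groups themselves have super-exponentially much torsion in their homology. These groups have no elements of finite order, and our method does not reach them. For closed surfaces and for the moduli spaces, we prove only lower bounds.

\section{The fixed points of the circle action.}\label{sec:fixed}

Homology and cohomology have coefficients in $\Fp$ unless others are shown. We write $b_k(Z)$ for the dimension of $H_k(Z)$ and $b(Z)$ for the sum of these dimensions. The Borel construction of a $G$-space $Z$ is $Z_{hG}$, and its cohomology is $H_G^*(Z)$. Let $T$ be the circle group and $C_p\subset T$ its subgroup of order $p$.

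\subsection{Surfaces with a direction.}

For $g,n\geq1$, let $X_{g,n}$ be the moduli space of closed Riemann surfaces of genus $g$ with distinct points $x_1,\dots,x_n$ and a tangent direction $v$ at $x_1$. These objects have no automorphisms, so $X_{g,n}$ is a manifold of dimension $6g-5+2n$. The group $T$ rotates $v$. The stabilizer of a point is the automorphism group of the pointed surface, which the derivative at $x_1$ embeds in $T$. We have
\[X_{g,n}/T=M_{g,n},\qquad (X_{g,n})_{hT}\simeq B\cM(S_{g,n}).\]
We abbreviate $X_{g,1}$ to $X_g$. This is a classifying space for $\cM(S_{g,1};\partial)$. It has the homotopy type of a finite complex with Euler characteristic zero.

The manifold $X_{g,n}$ is aspherical, and its fundamental group is a torsion-free extension of $\cM(S_{g,n})$ by $\bZ$. Hence its homology vanishes above degree $4g-3+n$. If $\psi$ generates $H^2(BT)$, the Gysin sequence gives isomorphisms
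\begin{equation}\label{eq:period}
\psi: H^k(\cM(S_{g,n}))\xrightarrow{\ \cong\ }H^{k+2}(\cM(S_{g,n}))\qquad k>4g-4+n.
\end{equation}

Let $F_{g,n}\subset X_{g,n}$ be the fixed set of $C_p$. It consists of the surfaces with an automorphism of order $p$ fixing the marked points.

\subsection{Symmetric gluing.}\label{sub:gluing}

Choose $r\geq\max(n,2)$ distinct points $z_i\in\mathbb{C}$ and exponents $a_i\in\{1,\dots,p-1\}$ whose sum is divisible by $p$. Such exponents exist whenever $r$ is even. Let $W\to\bP^1$ be the cyclic cover
\[w^p=\prod_{i=1}^r(z-z_i)^{a_i}.\]
It has genus $(r-2)(p-1)/2$. We mark the points $x_1,\dots,x_n$ above $z_1,\dots,z_n$ and choose a direction at $x_1$. We also choose a parameterized round disk $D\subset\bP^1$ which misses the $z_i$. Its preimage consists of $p$ parameterized disks which the deck group permutes cyclically.

Let $h\geq1$ and let $(\Sigma,x,v)\in X_h$. In the complete hyperbolic metric on $\Sigma\setminus x$, the horocycle of length one bounds a disk around $x$. This disk has a unique conformal parameterization by the unit disk for which $x$ is the center and $v$ is the positive real direction. Removing its interior gives a surface $\Sigma^\circ$ with parameterized boundary, which depends continuously on $(\Sigma,x,v)$.

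By replacing the $p$ disks of $W$ with surfaces $\Sigma_1^\circ,\dots,\Sigma_p^\circ$, we get a map
\begin{equation}\label{eq:mu}
\mu:X_h^p\longrightarrow X_{g,n},\qquad g=ph+(r-2)(p-1)/2.
\end{equation}
A generator of the deck group extends to an isomorphism from $\mu(\Sigma_1,\dots,\Sigma_p)$ to the surface built from the cyclically shifted tuple. It rotates the direction at $x_1$ by a primitive $p$th root of unity. So $\mu$ is $C_p$-equivariant when a suitable generator of $C_p$ shifts the factors of $X_h^p$. On the diagonal, it restricts to
\[\delta:X_h\longrightarrow F_{g,n}.\]

\begin{proposition}\label{prop:retract}
The map $\delta$ is injective on homology.
\end{proposition}

\begin{proof}
The genus of the quotient by the automorphism of order $p$ is locally constant on $F_{g,n}$. On the open and closed subset where it equals $h$, define a map $\rho$ to $X_h$ by taking this quotient. The marked point is the image of $x_1$. The direction is that of the image of an arc leaving $x_1$ in the direction $v$.

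The surface $\rho\delta(\Sigma,x,v)$ is $\Sigma^\circ$ with the disk $\bP^1\setminus D$ sewn in, so it is $\Sigma$ again. Its marked point is $z_1$, with a direction which does not depend on $\Sigma$. Move this point to the center of the disk and turn the direction to the positive real one. This is a homotopy from $\rho\delta$ to the identity.
\end{proof}

\subsection{Equivariant cohomology.}

We recall Borel's localization theorem. If $C_p$ acts smoothly on a manifold $Z$, then the inclusion of the fixed set induces isomorphisms
\begin{equation}\label{eq:borel}
H_k(BC_p\times Z^{C_p})\xrightarrow{\ \cong\ }H_k(Z_{hC_p})\qquad k>\dim Z.
\end{equation}
Indeed the relative groups are those of the pair $(Z/C_p,Z^{C_p})$.

Now let $Z$ be a $T$-space. The map $\pi:Z_{hC_p}\to Z_{hT}$ is a bundle with fiber $T/C_p$. A generator $\epsilon$ of $H^1(BC_p)$ restricts to a generator of $H^1(T/C_p)$. By the Leray-Hirsch theorem, $\pi^*$ is injective and
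\begin{equation}\label{eq:LH}
H^*_{C_p}(Z)\cong H_T^*(Z)\oplus\epsilon\cdot H_T^*(Z).
\end{equation}

\begin{lemma}\label{lem:coker}
Let $F$ be a union of components of $F_{g,n}$. Then
\[\dim H_T^k(F)=\sum_{j\geq0}b_{k-2j}(F),\]
and the cokernel of $H^k(F/T)\to H^k_T(F)$ has dimension at least $\sum_{j\geq1}b_{k-2j}(F)$.
\end{lemma}

\begin{proof}
The Betti numbers of $F$ are finite by \eqref{eq:borel} and \eqref{eq:LH} applied to $X_{g,n}$. Let $P$ and $P_T$ be the Poincar\'e series of $F$ and of $F_{hT}$. Since $F_{hC_p}=BC_p\times F$, formula \eqref{eq:LH} gives $(1+t)P_T=P/(1-t)$. This is the first claim. The injection $\pi^*$ sends the image of $H^k(F/T)$ into $1\otimes H^k(F)$. So this image has dimension at most $b_k(F)$, and the second claim follows.
\end{proof}

\section{Counting symmetric fat graphs.}\label{sec:count}

In this section, fat graphs are connected and have one boundary cycle. The automorphism group of such a graph is cyclic, since it acts on this cycle by rotations.

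By \cite{Harer86}, the group $\cM(S_{g,1})$ acts on a contractible cell complex of dimension $4g-3$. There is one orbit of cells for each isomorphism class of fat graphs $G$ of genus $g$ whose vertices are at least trivalent. A cell in this orbit has stabilizer $\Aut(G)$ and dimension $d(G)=\sum_v(\operatorname{val}(v)-3)$. Let $N_p(g)$ be the number of these classes for which $p$ divides $|\Aut(G)|$.

\begin{lemma}\label{lem:count}
There is a constant $c_0$, independent of $p$, such that $N_p(g)\leq c_0^g\,g^{2g/p}$.
\end{lemma}

\begin{proof}
Let $\varepsilon_h(e)$ be the number of pairings of the sides of a $2e$-gon which give an orientable surface of genus $h$. Harer and Zagier \cite{HZ} proved that
\[(e+1)\varepsilon_h(e)=(4e-2)\varepsilon_h(e-1)+(2e-1)(e-1)(2e-3)\varepsilon_{h-1}(e-2).\]
So $\varepsilon_h(e)\leq4\varepsilon_h(e-1)+4e^2\varepsilon_{h-1}(e-2)$, and by induction $\varepsilon_h(e)\leq8^ee^{2h}$.

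Let $G$ have $E\leq6g$ edges and an automorphism of order $p$. Subdivide each edge once. The automorphism acts freely on the $2E$ new edges, and the quotient is a fat graph with $e=2E/p$ edges. The associated cyclic cover of closed surfaces is branched at the puncture. It is therefore branched at two or more points, and by the Riemann-Hurwitz formula the quotient has genus $h\leq g/p$.

The subdivided graph is described by a pairing of $\bZ/2pe$ which is invariant under translation by $2e$. The quotient graph is described by the induced pairing of $\bZ/2e$, and each of its $e$ pairs can be lifted in $p$ ways. Hence
\[N_p(g)\leq\sum_{1\leq e\leq12g/p}\ \sum_{0\leq h\leq g/p}(8p)^ee^{2h}\leq12g^2\,(8p)^{12g/p}(6g)^{2g/p}.\]
Since $(8p)^{1/p}\leq4$, the lemma follows.
\end{proof}

\begin{corollary}\label{cor:upper}
Let $V$ be a finite-dimensional representation of $\cM(S_{g,1})$ over $\Fp$. For $k>4g-3$,
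\[\dim H_k(\cM(S_{g,1});V)\leq c_0^g\,g^{2g/p}\dim V.\]
\end{corollary}

\begin{proof}
In the spectral sequence of the action, the graph $G$ contributes $H_{k-d(G)}(\Aut(G);V')$ in total degree $k$, where $V'$ is $V$ twisted by a sign. Since $k>d(G)$, this group vanishes unless $p$ divides $|\Aut(G)|$. Since $\Aut(G)$ is cyclic, its dimension is at most $\dim V$.
\end{proof}

The next lemma transfers the growth found by Harer and Zagier to the bordered groups. Let $R(h)$ be the rank of the map $H^*(M_{h,1};\bQ)\to H^*(X_h;\bQ)$.

\begin{lemma}\label{lem:rank}
For $1\leq h\leq g$, we have $b(X_h)\geq R(h)\geq c^{-g}g^{2h}$.
\end{lemma}

\begin{proof}
The first inequality follows from the universal coefficient theorem. The Harer-Zagier formula reads
\[\sum_G\frac{(-1)^{d(G)}}{|\Aut(G)|}=\zeta(1-2h),\qquad\text{and}\qquad|\zeta(1-2h)|\geq\frac{2\,(2h-1)!}{(2\pi)^{2h}}.\]
The Euler characteristic of $H=H^*(M_{h,1};\bQ)$ is the sum of $(-1)^{d(G)}$ over the graphs whose automorphisms preserve the orientation of the cell. The two sums differ by at most the number of graphs with a non-trivial automorphism. Such an automorphism has order at most $12h$, so by lemma \ref{lem:count} this number is at most $12h\,c_0^hh^h$. Hence $\dim H\geq c^{-h}h^{2h}$ for large $h$, and for all $h$ after increasing $c$.

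By the Gysin sequence, $R(h)=\dim H/\psi H$. Since $\psi^{2h}=0$ in $H$, we have $\dim H\leq2h\,R(h)$. Finally, $(h/g)^{2h}\geq\exp(-g)$.
\end{proof}

\section{The torsion of the unbordered mapping class groups.}\label{sec:groups}

\subsection{Comparing the group with the moduli space.}

\begin{definition}
Fix $g$ and $n\geq0$. An integer $h\geq1$ is \textbf{admissible} if $g=ph+(r-2)(p-1)/2$ for an even integer $r\geq n+p+4$.
\end{definition}

Every $h\equiv g\pmod{p-1}$ with $1\leq h\leq g/p-(n+p+4)$ is admissible. So if $n+2p+5\leq y\leq g/p$, there is an admissible $h$ with $y-(n+2p+4)\leq h\leq y$. By lemma \ref{lem:rank}, it satisfies
\begin{equation}\label{eq:choice}
b(X_h)\geq R(h)\geq c^{-g}g^{2y}.
\end{equation}

\begin{proposition}\label{prop:main}
Let $h$ be admissible. If $n=0$, assume that $p\geq5$. For every $k\geq4h$,
\[b_k(\cM(S_{g,n}))+b_{k+1}(M_{g,n})\ \geq\ \tfrac12\,b(X_h).\]
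\end{proposition}

We prove this now for $n\geq1$ and return to closed surfaces in section \ref{sub:closed}.

For any $n\geq 0$, put $\Gamma=\cM(S_{g,n})$ and let $\cT$ be the Teichm\"uller space. Triangulate $\cT$ equivariantly, so that the stabilizer of each simplex fixes it pointwise. Let $Z\subset M_{g,n}$ be the closed set of pointed surfaces with an automorphism of order $p$, and let $\widehat Z$ be its preimage in $B\Gamma=\cT_{h\Gamma}$. Outside $Z$, the stabilizers have order prime to $p$. Hence $H^*(M_{g,n},Z)\cong H^*(B\Gamma,\widehat Z)$, and we get a long exact sequence
\begin{equation}\label{eq:MV}
H^k(M_{g,n})\to H^k(\Gamma)\oplus H^k(Z)\to H^k(\widehat Z)\to H^{k+1}(M_{g,n}).
\end{equation}
In particular,
\begin{equation}\label{eq:coker}
b_k(\Gamma)+b_{k+1}(M_{g,n})\geq\dim\operatorname{coker}\big(H^k(Z)\to H^k(\widehat Z)\big).
\end{equation}

\begin{proof}[Proof of proposition \ref{prop:main} for $n\geq1$.]
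In this case, $\widehat Z\to Z$ is equivalent to $(F_{g,n})_{hT}\to F_{g,n}/T$. By lemma \ref{lem:coker} and proposition \ref{prop:retract}, the right side of \eqref{eq:coker} is at least $\sum_{j\geq1}b_{k-2j}(X_h)$. The homology of $X_h$ vanishes above degree $4h-2$, so this sum contains all its Betti numbers of one parity. It equals $b(X_h)/2$ because $X_h$ has Euler characteristic zero.
\end{proof}

\subsection{Punctured surfaces.}

\begin{proof}[Proof of theorem \ref{thm:punctured}.]
The rational homology of $\Gamma$ vanishes in degrees $k>4g-4+n$, so there $\tau_k(\Gamma)=b_k(\Gamma)$. For the lower bound, we may by \eqref{eq:period} assume that $k$ exceeds both $4g$ and the dimension of $M_{g,n}$. We then apply proposition \ref{prop:main} and use \eqref{eq:choice} with $y=g/p$.

For the upper bound, forget the last $n-1$ punctures. By the Birman exact sequence, the kernel $K$ of $\Gamma\to\cM(S_{g,1})$ is an iterated extension of $n-1$ free groups of ranks $2g,\dots,2g+n-2$. Its homology lies in degrees at most $n-1$ and has dimension at most $(2g+n)^{n-1}$. The terms of total degree $k$ in the Hochschild-Serre spectral sequence are therefore groups $H_{k-i}(\cM(S_{g,1});H_i(K))$ with $k-i>4g-3$. Corollary \ref{cor:upper} bounds each of them.
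\end{proof}

\begin{example}
By \eqref{eq:MV}, \eqref{eq:period} and lemma \ref{lem:coker}, we have the exact formula
\[b_k(\cM(S_{g,n}))=\sum_{j\equiv k\bmod 2}b_j(F_{g,n})\qquad k>4g-4+n.\]
Take $g=2$, $n=1$ and $p=5$. The only surface which contributes is $y^2=x^5-1$. Its automorphism of order $5$ has three fixed points, two of which are exchanged by the hyperelliptic involution. So $F_{2,1}$ consists of two circles and $b_k=2$. This agrees with the groups $\bZ/2\oplus\bZ/120\oplus\bZ/10$ and $\bZ/2\oplus\bZ/6$ found in \cite{Godin} in high odd and even degrees.
\end{example}

\subsection{Closed surfaces.}\label{sub:closed}

Without a puncture there is no circle action. When $p\geq5$, we can choose a symmetry which singles out a point by itself.

\begin{proof}[Proof of proposition \ref{prop:main} for $n=0$.]
Choose $s$ with $2\leq s\leq p+1$ and $s\equiv3r-2\pmod p$, and put $t=r-1-s$. Then $t\geq2$, and $p$ divides $1+2s+3t$. We build $W$ with $a_1=1$, with $s$ exponents equal to $2$ and with $t$ exponents equal to $3$. This gives a map $\delta:X_h\to F_{g,1}$.

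Call a group $E$ of order $p$ acting on a closed Riemann surface $\Sigma$ \emph{special} if it has the topological type of the actions in the image of $\delta$. A change of generator multiplies all exponents by the same unit. So exactly one fixed point $x_E$ has an exponent which is not repeated. The normalizer $N$ of $E$ in $G=\Aut(\Sigma)$ must fix $x_E$, and hence it is cyclic.

Let $P$ be a Sylow $p$-subgroup of $G$ containing $E$. The center of $P$ is a non-trivial $p$-subgroup of the cyclic group $N$, so it contains $E$. Hence $P\subset N$ and $P$ is cyclic. It follows that all subgroups of order $p$ of $G$ are conjugate to $E$. It also follows that the restriction $H^*(G)\to H^*(N)$ is an isomorphism \cite[X.7]{Brown}.

The set $Z$ is a finite union of closed subsets, one for each topological type of action. We have just seen that the subset $Z_0$ of the special type meets none of the others. So it is open and closed in $Z$. Let $\cT_0\subset\cT$ be its preimage, and let $\cT_0'$ be the space of pairs consisting of a point of $\cT_0$ and a special subgroup of its stabilizer. Above an orbit of simplices of $\cT_0$ with stabilizer $G$, there is a single orbit of simplices of $\cT_0'$, with stabilizer $N$. Hence $\cT_0'\to\cT_0$ induces a homeomorphism of orbit spaces and an isomorphism in equivariant cohomology.

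The directions at $x_E$ form a principal $T$-bundle over $\cT_0'$, and $\Gamma$ acts freely on its total space. The quotient is a union $F$ of components of $F_{g,1}$ which contains $\delta(X_h)$. This identifies $H^k(Z_0)\to H^k(\widehat Z_0)$ with $H^k(F/T)\to H^k_T(F)$. The cokernel of this map is a summand of the one in \eqref{eq:coker}. We finish as for $n\geq1$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:closed}.]
For $k\geq6g-5$, we have $b_{k+1}(M_{g,0})=0$ and $\tau_k(\Gamma)=b_k(\Gamma)$. Choose an admissible $h$ satisfying \eqref{eq:choice} with $y=g/p$. The claim for $p\geq5$ follows from proposition \ref{prop:main}.

Now let $p$ be any prime. Let $Y$ be the moduli space of closed surfaces of genus $g$ with an orthonormal basis of holomorphic one-forms. Automorphisms act faithfully on one-forms, so $Y$ is a manifold of dimension $g^2+6g-6$. The group $U(g)$ acts on it, and $Y_{hU(g)}\simeq B\Gamma$.

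Build $\delta:X_h\to F_{g,1}$ from any cover $W$ with $r$ branch points. Since $X_h$ is connected, a generator of the deck group acts on the one-forms of the surfaces $\delta(\Sigma)$ by a single conjugacy class of matrices. Let $A\in U(g)$ belong to this class, let $L$ be its centralizer, and let $C_p$ act on $Y$ through $A$. We will bound $b(Y^A)$ from above and from below.

The bundle $Y_{hC_p}\to B\Gamma$ has fiber $U(g)/C_p$. It is pulled back from $BU(g)$, so $\Gamma$ acts trivially on the homology of the fiber. This fiber has dimension $g^2$, and the fibration $U(g)\to U(g)/C_p\to BC_p$ shows that each of its Betti numbers is at most $2^g$. By \eqref{eq:borel} and the Serre spectral sequence,
\begin{equation}\label{eq:above}
b(Y^A)=b_{k_0+g^2}(Y_{hC_p})\leq2^g(g^2+1)\max_{k_0\leq k\leq k_0+g^2}b_k(\Gamma).
\end{equation}

Each point of $Y^A$ has a unique automorphism with matrix $A$. The quotient surface has genus $\dim\ker(A-1)=h$, so this automorphism has $r$ fixed points. Choosing one of them defines an $L$-equivariant covering $Y'\to Y^A$ of degree $r$. Taking the quotient surface with the image of the chosen point defines an $L$-invariant map $q:Y'\to M_{h,1}$.

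Let $\widetilde X\to X_h$ be the principal $L$-bundle of bases for $\delta(\Sigma)$ in which the generator has matrix $A$. It maps equivariantly to $Y^A$. The covering $Y'$ is trivial over $\widetilde X$, with one sheet for each branch point $z_i$. By the homotopy in the proof of proposition \ref{prop:retract}, the map $q$ on each sheet is $L$-invariantly homotopic to the projection $\widetilde X\to X_h\to M_{h,1}$. The composition
\[H^*(M_{h,1};\bQ)\xrightarrow{q^*}H_L^*(Y';\bQ)\xrightarrow{\text{transfer}}H_L^*(Y^A;\bQ)\to H^*_L(\widetilde X;\bQ)=H^*(X_h;\bQ)\]
is therefore $r$ times the usual map. It has rank $R(h)$ and vanishes above degree $4h$.

The ring $H^*(BL;\bQ)$ is polynomial on $g$ generators of positive even degree. Its part of degree at most $4h$ has dimension at most $\binom{g+2h}{g}\leq4^g$. The Serre spectral sequence over $BL$ now gives
\begin{equation}\label{eq:below}
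R(h)\leq4^g\dim H^*(Y^A;\bQ)\leq4^g\,b(Y^A).
\end{equation}
The second inequality requires that $Y^A$ have finitely generated integral homology. This holds because, by polar decomposition, it is a deformation retract of the algebraic variety obtained by allowing all bases. Together with \eqref{eq:choice}, the inequalities \eqref{eq:above} and \eqref{eq:below} prove the theorem.
\end{proof}

\section{The torsion of the moduli spaces.}\label{sec:moduli}

In high degrees, the second term in proposition \ref{prop:main} vanishes. We now show that in the stable range the first term is negligible.

\begin{lemma}\label{lem:stable}
For $k\leq(2g-2)/3$, we have $b_k(\cM(S_{g,n}))\leq c^k$.
\end{lemma}

\begin{proof}
Call a connected space \emph{small} if its Poincar\'e series has positive radius of convergence. Over a small simply connected base, a fibration with small fiber has a small total space. The loop space of a small simply connected space is small, by the cobar construction.

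The spectrum $\Sigma^4\mathbb{CP}^\infty_{-1}$ has one cell in each positive even dimension. Let $U$ be its infinite loop space. The skeletal filtration bounds the Betti numbers of $U$ by those of $Q(\bigvee_{j\geq1}S^{2j})$. The homology of this space is a free graded commutative algebra on iterated Dyer-Lashof operations applied to the spheres \cite{CLM}. Each operation which occurs has positive degree and is determined by that degree, so there are at most $2^k$ generators of degree $k$. Hence $U$ is small.

The fiber of the $4$-connected cover $U'\to U$ is built from three Eilenberg-MacLane spaces of finitely generated abelian groups. These are small by the computations of Cartan and Serre, and so $U'$ is small. Looping four times, we see that $\Omega_0^\infty\mathbb{CP}^\infty_{-1}$ is small.

By the Madsen-Weiss theorem and \eqref{eq:stable}, the required bound holds for $\cM(S_{g,n};\partial)$. The lemma follows from the fibration
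\[B\cM(S_{g,n};\partial)\to B\cM(S_{g,n})\to BT^n.\qedhere\]
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:moduli}.]
Put $y=\min((k-1)/4,\,g/p)$ and choose an admissible $h\leq y$ satisfying \eqref{eq:choice}. The rational Betti numbers of $M_{g,n}$ are those of $\Gamma$, and so they are bounded by its mod $p$ Betti numbers. Proposition \ref{prop:main} in degree $k-1$ and lemma \ref{lem:stable} give
\[\tau_k(M_{g,n})\ \geq\ \tfrac12b(X_h)-b_{k-1}(\Gamma)-b_k(\Gamma)\ \geq\ c^{-g}g^{2y}-2c^g.\]
Since $k\geq\alpha g$, the first term on the right is more than twice the second when $g$ is large. As $2y\geq\min(k/2,2g/p)-1/2$, the theorem follows.
\end{proof}

\section{Higher Kudo-Araki-Dyer-Lashof operations.}\label{sec:ops}

Take $r=2$ and $n=1$ in section \ref{sub:gluing}. Then $W$ is a sphere with a rotation of order $p$, and the composition
\[(X_h^p)_{hC_p}\xrightarrow{\ \mu\ }(X_{ph})_{hC_p}\xrightarrow{\ \pi\ }(X_{ph})_{hT}\]
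realizes the gluing homomorphism $\bZ/p\ltimes\cM(S_{h,1};\partial)^p\to\cM(S_{ph,1})$ of \cite{Godin}. If $e_i$ is the standard generator of $H_i(C_p)$, her operations are
\[Q_{i,p}(x)=\pi_*\mu_*(e_i\otimes x^{\otimes p}).\]
We will use Steenrod's isomorphism $H_*((X_h^p)_{hC_p})\cong H_*(C_p;H_*(X_h)^{\otimes p})$, which respects cap products with $H^*(C_p)$. It shows that $e_i\otimes x^{\otimes p}\neq0$ whenever $x\neq0$.

\begin{lemma}\label{lem:inj}
The map $\mu_*:H_m((X_h^p)_{hC_p})\to H_m((X_{ph})_{hC_p})$ is injective for $m>6ph-3$.
\end{lemma}

\begin{proof}
Both manifolds have dimension at most $6ph-3$. By \eqref{eq:borel}, the map $\mu_*$ is identified with
\[(1\times\delta)_*:H_m(BC_p\times X_h)\to H_m(BC_p\times F_{ph,1}).\]
This is injective by proposition \ref{prop:retract}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:ops}.]
The class $\psi$ restricts to a generator of $H^2(C_p)$, so $\psi\cap Q_{i+2,p}(x)$ equals $Q_{i,p}(x)$ up to a unit. By the dual of \eqref{eq:period}, these two classes vanish together when $pk+i\geq4ph-2$. We may therefore assume that $pk+i>6ph-3$.

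By lemma \ref{lem:inj}, the classes $z_j=\mu_*(e_j\otimes x^{\otimes p})$ are non-zero for $j\geq i$. By \eqref{eq:LH}, at least one of $\pi_*z_j$ and $\pi_*(\epsilon\cap z_j)$ is non-zero.

If $p$ is odd and $i$ is even, then $\epsilon\cap e_i=0$. Hence $Q_{i,p}(x)=\pi_*z_i\neq0$. If $p=2$, then $\epsilon\cap e_{i+1}=e_i$. The two classes for $j=i+1$ are then $Q_{i+1,2}(x)$ and $Q_{i,2}(x)$.
\end{proof}

\end{document}
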